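\documentclass{elsarticle}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\vec#1{\boldsymbol{#1}}
\def\R{\mathbb{R}}
\def\bA{\mathbb{A}}
\def\bB{\mathbb{B}}
\def\bD{\mathbb{D}}
\def\bE{\mathbb{E}}
\def\bF{\mathbb{F}}
\def\bG{\mathbb{G}}
\def\bI{\mathbb{I}}
\def\bJ{\mathbb{J}}
\def\bL{\mathbb{L}}
\def\bM{\mathbb{M}}
\def\bO{\mathbb{O}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bS{\mathbb{S}}
\def\bT{\mathbb{T}}
\def\bW{\mathbb{W}}
\def\bd{\vec{d}}
\def\be{\vec{e}}
\def\bn{\vec{n}}
\def\bp{\vec{p}}
\def\bq{\vec{q}}
\def\bu{\vec{u}}
\def\bv{\vec{v}}
\def\bw{\vec{w}}
\def\bz{\vec{z}}
\def\bxi{\vec{\xi}}
\def\bphi{\vec{\varphi}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
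\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{frontmatter}

\title{On flows of viscoelastic fluids of Johnson--Segalman type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Johnson--Segalman model combines linear relaxation with an objective derivative that depends on a slip parameter $a\in[-1,1]$. In the absence of stress diffusion, Lions and Masmoudi constructed large-data weak solutions in the corotational case $a=0$. We construct them for every other value of $a$, in every bounded Lipschitz domain of dimension $d\ge2$ with the no-slip condition, and for all data of finite energy. The equations contain no defect measure. The energy inequality holds at all times outside a single interval of arbitrarily small prescribed length, and on that interval it holds up to an arbitrarily small prescribed error. The main tool is a convex integration theorem that turns approximate solutions into exact ones. For $|a|<1$ it exploits the dependence of the stress on the deformation path. The result extends to fluids with several relaxation mechanisms, including the Burgers model.
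\end{abstract}

\end{frontmatter}

\section{Introduction}

Several of the most widely used viscoelastic rate-type models relax linearly. This is so for the model of Johnson and Segalman~\cite{JS}, for its endpoints, which are the models A and B of Oldroyd~\cite{Ol}, and for the Burgers model. Their energy bounds the elastic stress only in $L^1$. Approximate stresses may therefore concentrate as well as oscillate, and this has obstructed a large-data theory.

Local and small-data strong solutions go back to Guillop\'e and Saut~\cite{GS}. Lions and Masmoudi~\cite{LM} obtained global weak solutions for the corotational derivative, for which the stress is bounded in $L^2$. A quadratic relaxation term also gives an $L^2$ bound. Building on Masmoudi~\cite{Mas}, this was turned into an existence theory for the Giesekus model by Bul\'i\v{c}ek, Los, Lu and M\'alek~\cite{BLLM} in two dimensions and by Bul\'i\v{c}ek, Los and M\'alek~\cite{BLM} in all dimensions. The latter paper, which is our starting point, covers relaxation of at least quadratic growth and points out that its method does not reach linear relaxation. That case is still listed as unsolved in~\cite{BLW}. The available large-data results either add stress diffusion, see \cite{BB,CK,BBM}, or weaken the concept of solution, see~\cite{ALR}. Here we treat linear relaxation with neither modification.

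\medskip

We work in the following setting:
\begin{equation}\label{setting}
\textrm{\begin{minipage}{10cm}
$\bullet$ $d\ge2$ and $\Omega\subset\R^d$ is a bounded Lipschitz domain,\\
$\bullet$ $T\in(0,\infty)$ and $Q_T:=(0,T)\times\Omega$,\\
$\bullet$ $a\in[-1,1]\setminus\{0\}$ and $\cA(\bL):=\frac{1+a}{2}\bL-\frac{1-a}{2}\bL^T$.
\end{minipage}}
\end{equation}
Thus $\cA(\nabla\bv)=\bW+a\bD$, where $\bW$ and $\bD$ are the antisymmetric and symmetric parts of $\nabla\bv$. For constants $G,\tau,\rho,\nu>0$ and a body force $\vec f$, the velocity $\bv$, the pressure $p$ and the positive definite tensor $\bB$ are to satisfy in $Q_T$
\begin{align}
\diver\bv&=0,\label{eq1}\\
\rho\partial_t\bv+\rho\diver(\bv\otimes\bv)+\nabla p-\diver(2\nu\bD+aG\bB)&=\rho\vec f,\label{eq2}\\
\partial_t\bB+\bv\cdot\nabla\bB-\cA(\nabla\bv)\bB-\bB\cA(\nabla\bv)^T+\frac1\tau(\bB-\bI)&=\bO,\label{eq3}
\end{align}
subject to
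\begin{equation}\label{ibc}
\bv=\vec0\ \text{ on }(0,T)\times\partial\Omega,\qquad \bv(0)=\bv_0,\qquad \bB(0)=\bB_0:=\bF_0\bF_0^T .
\end{equation}
In terms of $\bS:=aG(\bB-\bI)$, equation \eqref{eq3} takes the form familiar from \cite{GS,LM},
\[
\tau\big(\partial_t\bS+\bv\cdot\nabla\bS+\bS\bW-\bW\bS-a(\bD\bS+\bS\bD)\big)+\bS=2a^2G\tau\bD .
\]
Let $\psi(\bB):=\frac G2(\tr\bB-d-\ln\det\bB)$. For smooth solutions the quantity
\begin{equation}\label{excess}
\begin{split}
\cE(t):={}&\int_\Omega\Big(\frac\rho2|\bv(t)|^2+\psi(\bB(t))\Big)-\int_\Omega\Big(\frac\rho2|\bv_0|^2+\psi(\bB_0)\Big)\\
&+\int_0^t\!\!\int_\Omega\Big(2\nu|\bD|^2+\frac G{2\tau}\tr(\bB+\bB^{-1}-2\bI)\Big)-\int_0^t\rho\langle\vec f,\bv\rangle
\end{split}
\end{equation}
vanishes. The energy inequality at time $t$ reads $\cE(t)\le0$.

\smallskip\noindent
In brief, we prove the following.
\begin{thm*}
Assume \eqref{setting}. For all data of finite energy and every $\varepsilon>0$, the problem \eqref{eq1}--\eqref{ibc} has a global weak solution. It satisfies $\cE\le\varepsilon$ at all times and $\cE\le0$ outside one time interval of length $\varepsilon$.
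\end{thm*}
\noindent The exact statement is Theorem~\ref{main}.

\medskip

We do not exclude concentrations of the stress. We create them on purpose, in order to cancel the error in the momentum equation. A stress of size $N^4$ on a set of measure $N^{-4}$ exerts a force of order one, and we produce it and remove it again at a viscous cost that vanishes as $N\to\infty$. For $|a|=1$ two strong shears do this. For $|a|<1$ the stress stays bounded in any simple shear, however strong. But the stress then depends on the path of the deformation, and a sequence of alternating fine shears makes it grow exponentially while hardly moving the fluid. This leads to our second main result, Theorem~\ref{real}.

The price is an energy input proportional to the $L^1$ norm of the error. To recover it, we design approximations whose error, of size $\beta$, removes energy at a rate proportional to $\beta\|\bD\|_\infty$. If $\int\|\bD\|_\infty$ stays bounded on a short time interval as $\beta\to0$, the approximations converge there to a solution. If it does not, the energy removed exceeds the price before the interval ends.

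The iteration belongs to the method of convex integration, brought into fluid mechanics by De~Lellis and Sz\'ekelyhidi~\cite{DS} and used by Wiedemann~\cite{Wi} to solve the Euler equations for all data. Our stressed layers are elastic relatives of the Mikado flows of~\cite{DaS}. The use of concentration to defeat a dissipative term comes from \cite{BV,MS}, see also \cite{BMS} for power-law fluids and \cite{LQZZ} for non-uniqueness in a hyperviscous Oldroyd-type model. Perturbations by volume-preserving diffeomorphisms, which keep a transport equation exact, were used for ideal magnetohydrodynamics in \cite{EPP,GiS}. The idea of propagating compactness from the initial time is that of \cite{LM,Mas,BLM}.

The result has limits. We do not know whether the exceptional interval can be removed, so we fall short of a complete analogue of Leray's theorem. We claim neither uniqueness nor the convergence of standard regularizations. Finally, $\nabla\bv\,\bB$ need not be integrable. Equation \eqref{eq3} therefore holds along almost every trajectory, and in the sense of distributions it holds in its factorized form $\bB=\bF\bF^T$, the form used in \cite{Mas} and \cite[Sect.~3.1]{BLM}.

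The rest of this section fixes the notation, collects three tools and states the two theorems. Theorem~\ref{real} is proved in Section~\ref{S2} and Theorem~\ref{main} in Section~\ref{S3}. Section~\ref{S4} deals with several relaxation mechanisms.

\subsection{Basic notation}

We write $(\nabla\bu)_{ij}=\partial_ju_i$, $\bD\bu:=\frac12(\nabla\bu+(\nabla\bu)^T)$ and $(\bu\otimes\bz)_{ij}=u_iz_j$. The symbol $|\cdot|$ stands for the Euclidean norm, the Frobenius norm or the Lebesgue measure, $\chi_O$ for a characteristic function, and $\|\cdot\|_q$ for the norm in $L^q(\Omega)$. We put
\[
\cV:=\{\bphi\in(\cC_c^\infty(\Omega))^d;\ \diver\bphi=0\},
\]
and denote by $H$ and $V$ its closures in $L^2$ and in $W^{1,2}$. Their elements are extended by zero outside $\Omega$.

For a symmetric tensor field $\bS\in L^1(\Omega)$ let $[\bS]$ be the functional $\bphi\mapsto\int_\Omega\bS:\bD\bphi$ on $\cV$. Note that $[\pi\bI]=0$ for scalar $\pi$. These functionals form a Banach space $Y$ with the quotient norm
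\[
\|\ell\|_Y:=\inf\{\|\bS\|_1;\ \ell=[\bS]\}.
\]
By Korn's inequality, $V\subset H\subset V^*\subset Y$ continuously, and $\cV$ is dense in each of these spaces.

Except in the statement of Theorem~\ref{main} and in Section~\ref{S4}, we take $\rho=2\nu=G=\tau=1$. Other values only change the constants in the estimates.

\subsection{Mathematical and convergence tools}

In this subsection $t_0\in[0,T)$ is an arbitrary initial time. We use the following form of the DiPerna--Lions theory.

\begin{prop}[Flows and their stability, see \cite{DL}]\label{flow}
Every $\bv\in L^2(t_0,T;V)$ has a flow $X_t$, unique up to null sets. Each $X_t$ is an essentially invertible measure-preserving map of $\Omega$, and for a.a. $y$ the curve $t\mapsto X_t(y)$ is an absolutely continuous integral curve of $\bv$ with $X_{t_0}(y)=y$.

Let $\bv_k\in L^2(t_0,T;V)$ converge to $\bv$ in $L^2(t_0,T;H)$, let $X^k_t$ be their flows, and let $h\in L^q(\Omega)$, $1\le q<\infty$. Then $h\circ X^k_t\to h\circ X_t$ and $h\circ(X^k_t)^{-1}\to h\circ X_t^{-1}$ in $\cC([t_0,T];L^q(\Omega))$.
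\end{prop}

By density, the convergence extends to time-dependent $h$ in $\cC([t_0,T];L^q(\Omega))$ or in $L^q((t_0,T)\times\Omega)$, in the norm of the respective space.

Let $\bB_0\in L^1(\Omega)$ be symmetric and positive definite a.e. Put $\bL(t,y):=\nabla\bv(t,X_t(y))$. For a.a. $y$ the \emph{propagator} $\bP(t,s)=\bP(t,s,y)$ of $\bv$ is defined by $\partial_t\bP=\cA(\bL)\bP$, $\bP(s,s)=\bI$. We set
\begin{equation}\label{Bv}
\begin{gathered}
\hat\bB(t):=e^{t_0-t}\,\bP(t,t_0)\bB_0\bP(t,t_0)^T+\int_{t_0}^te^{s-t}\,\bP(t,s)\bP(t,s)^T\,ds,\\
\bB[\bv](t):=\hat\bB(t)\circ X_t^{-1},\qquad \Theta(t):=\int_{t_0}^t\|\bD\bv\|_\infty .
\end{gathered}
\end{equation}
Then $\hat\bB$ is positive definite and
\begin{equation}\label{Bode}
\partial_t\hat\bB=\cA(\bL)\hat\bB+\hat\bB\cA(\bL)^T-\hat\bB+\bI,\qquad \hat\bB(t_0)=\bB_0 .
\end{equation}
So $\bB[\bv]$ is the solution of \eqref{eq3} along the trajectories of $\bv$.

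\begin{prop}[Properties of the stress]\label{stress}
\emph{(i)} If $\Theta(T)<\infty$, then
\begin{equation}\label{Bbound}
|\hat\bB(t,y)|\le e^{2\Theta(t)}(\sqrt d+|\bB_0(y)|)
\end{equation}
and $\bB[\bv]\in\cC([t_0,T];L^1(\Omega))$. The map $\bB_0\mapsto\bB[\bv](t)$ is Lipschitz in $L^1(\Omega)$ with constant $e^{2\Theta(t)}$.

\emph{(ii)} Let $\bv_k\to\bv$ in $L^2(t_0,T;V)$. If $\bB[\bv_k]$ converges in $\cC([t_0,T];L^1(\Omega))$, then its limit is $\bB[\bv]$. It does converge if the corresponding $\Theta_k(T)$ are bounded.
\end{prop}
\begin{proof}
The symmetric part of $\cA(\nabla\bv)$ is $a\bD\bv$, so the operator norm of $\bP(t,s)$ is at most $e^{\Theta(t)-\Theta(s)}$. With dominated convergence and Proposition~\ref{flow}, this gives (i).

In (ii) we have $\bL_k\to\bL$ in $L^2((t_0,T)\times\Omega)$. Along a subsequence, $\bL_k(\cdot,y)\to\bL(\cdot,y)$ in $L^2(t_0,T)$ for a.a. $y$, and so $\hat\bB_k(\cdot,y)\to\hat\bB(\cdot,y)$ uniformly. Both assertions now follow from Proposition~\ref{flow}, the second one with the help of \eqref{Bbound}.
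\end{proof}

The last tool is proved by the variable mollification of Meyers and Serrin.

\begin{prop}[The norm of $Y$]\label{dual}
For every $\ell\in Y$,
\[
\|\ell\|_Y=\sup\{\langle\ell,\bphi\rangle;\ \bphi\in\cV,\ \|\bD\bphi\|_\infty\le1\}.
\]
\end{prop}
\begin{proof}
Let $\ell=[\bS]$ and let $m$ be the supremum. Clearly $m\le\|\ell\|_Y$. By the Hahn--Banach theorem, $\ell$ is represented by a symmetric tensor-valued measure $\bM$ on $\Omega$ of total variation at most $m$. By de Rham's theorem, $\bT:=\bM-\bS-\pi\bI$ is divergence-free for some distribution $\pi$. Fix $q\in(1,\frac d{d-1})$. Since $\Delta\pi=\diver\diver(\bM-\bS)$, we have $\bT\in W^{-1,q}_{loc}(\Omega)$.

Take a locally finite partition of unity $\zeta_j\in\cC_c^\infty(\Omega)$ and put $\mathcal J h:=\sum_j\omega_j*(\zeta_jh)$. Here $\omega_j$ are mollifiers with radii so small that the sum is locally finite in $\Omega$. As $\sum_j\nabla\zeta_j=\vec0$,
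\[
\diver\mathcal J\bT=\sum_j\big(\omega_j*(\bT\nabla\zeta_j)-\bT\nabla\zeta_j\big).
\]
Given $\sigma>0$, we reduce the radii until this series has norm at most $\sigma$ in $W^{-1,q}(\R^d)$ and $\|\bS-\mathcal J\bS\|_1\le\sigma$. By Korn's inequality,
\[
\Big|\int_\Omega(\mathcal J\bM-\mathcal J\bS):\bD\bphi\Big|\le C\sigma\|\bD\bphi\|_{q'}\qquad\text{for all }\bphi\in\cV .
\]
Hence $[\mathcal J\bM-\mathcal J\bS]$ has a representative of $L^q$ norm at most $C\sigma$. Since $\|\mathcal J\bM\|_1\le m$, we get $\|\ell\|_Y\le m+C\sigma$.
\end{proof}

\subsection{Formulation of the main results}

\begin{thm}\label{main}
Assume \eqref{setting} and let $G,\tau,\rho,\nu,\varepsilon>0$. Let $\vec f\in\cC([0,T];V^*)$, $\bv_0\in H$ and $\bF_0\in(L^2(\Omega))^{d\times d}$, with $\det\bF_0>0$ a.e. and $\ln\det\bF_0\in L^1(\Omega)$. Then there are $\bv$, $\bF$ and $\bB=\bF\bF^T$ with
\begin{gather*}
\bv\in\cC_{weak}([0,T];H)\cap L^2(0,T;V),\qquad \lim_{t\to0+}\|\bv(t)-\bv_0\|_2=0,\\
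\bF\in\cC([0,T];(L^2(\Omega))^{d\times d}),\qquad \bF^{-1}\in(L^2(Q_T))^{d\times d},\\
\det\bF>0\ \text{ a.e. in }Q_T,\qquad \ln\det\bF\in\cC([0,T];L^1(\Omega)),
\end{gather*}
such that, for all $t\in[0,T]$, $\bphi\in\cV$ and $\bA\in(\cC^1(\overline\Omega))^{d\times d}$,
\begin{gather}
\rho\int_\Omega(\bv(t)-\bv_0)\cdot\bphi+\int_0^t\!\!\int_\Omega(2\nu\bD+aG\bB-\rho\bv\otimes\bv):\nabla\bphi=\int_0^t\rho\langle\vec f,\bphi\rangle,\label{weakv}\\
\begin{split}
\int_\Omega(\bF(t)-\bF_0):\bA={}&\int_0^t\!\!\int_\Omega\bF:(\bv\cdot\nabla\bA)\\
&+\int_0^t\!\!\int_\Omega\Big(\cA(\nabla\bv)\bF-\frac1{2\tau}(\bF-\bF^{-T})\Big):\bA .
\end{split}\label{weakF}
\end{gather}
Equation \eqref{eq3} holds along almost every trajectory of $\bv$. Moreover, there is $t_*\in[0,T]$ such that $\bD\in L^1(0,t_*;L^\infty(\Omega))$ and
\begin{equation}\label{enineq}
\cE(t)\le0\ \text{ for all }t\in[0,T]\setminus(t_*,t_*+\varepsilon),\qquad \cE(t)\le\varepsilon\ \text{ for all }t\in[0,T].
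\end{equation}
\end{thm}

For the second result fix $t_0$ and $\bB_0$ as in \eqref{Bv}, and $\vec f\in\cC([0,T];V^*)$. The \emph{residual} of a velocity field $\bv$ is
\[
\ell[\bv]:=\partial_t\bv+\big[\bD\bv+a\bB[\bv]-\bv\otimes\bv\big]-\vec f .
\]
We call $\bv$ a \emph{solution} on $[t_0,t_1]$ if $\bv\in\cC_{weak}([t_0,t_1];H)\cap L^2(t_0,t_1;V)$, $\bB[\bv]\in\cC([t_0,t_1];L^1(\Omega))$ and $\ell[\bv]=0$ as a $Y$-valued distribution. We call $\bv$ a \emph{subsolution} on $[t_0,T]$ if
\begin{itemize}
\item $\bv\in\cC([t_0,T];H)\cap L^2(t_0,T;V)$ and $\Theta(T)<\infty$;
\item for every $t'\in(t_0,T)$, $\bv$ is smooth and compactly supported in $[t',T]\times\Omega$;
\item $\ell[\bv](t)\to0$ in $Y$ as $t\to t_0+$.
\end{itemize}
The residual of a subsolution belongs to $\cC([t_0,T];Y)$.

\begin{thm}\label{real}
There is $C_*=C_*(a,d)$ with the following property. For every subsolution $\bv$ on $[t_0,T]$ and every $\sigma>0$ there is a solution $\tilde\bv\in\cC([t_0,T];H)$ with $\tilde\bv(t_0)=\bv(t_0)$ and
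\begin{align}
\|\tilde\bv-\bv\|_{L^\infty((t_0,T)\times\Omega)}+\|\tilde\bv-\bv\|_{L^2(t_0,T;V)}&\le\sigma,\label{real1}\\
\sup_t\|\bB[\tilde\bv]-\bB[\bv]\|_1&\le C_*\sup_t\|\ell[\bv]\|_Y .\label{real2}
\end{align}
\end{thm}

It is essential that $C_*$ does not depend on $\bv$. The theorem also shows that \eqref{enineq} is far from automatic. If $\vec f=\vec0$ and $\bB_0=\bI$, every divergence-free field in $\cC_c^\infty(Q_T)$ is a subsolution. Hence it is a uniform limit of solutions that start from rest.

\section{Proof of Theorem~\ref{real}}\label{S2}

We denote by $C_0$ constants that depend only on $a$ and $d$, and by $C_1$ constants that may also depend on the given velocity $\bv$. Perturbations of the velocity are measured by
\[
\|\bw\|_*:=\|\nabla\bw\|_{L^2(\R\times\Omega)}+\sup_t\big(\|\bw\|_\infty+\|\nabla\bw\|_1+\|\partial_t\bw\|_Y\big).
\]
In Subsections~\ref{ss21}--\ref{ss23}, $\bv$ is smooth, divergence-free and compactly supported in $[s_0,s_1]\times\Omega$, and
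\[
\varkappa:=(s_1-s_0)\big(1+\sup_t\|\nabla\bv\|_\infty\big)\le1 .
\]
Its flow $X_t$ starts at $s_0$. By Gronwall's lemma, $\nabla X_t$, its inverse and the propagator of $\bv$ differ from $\bI$ by at most $C_0\varkappa$. For open $O\subset\Omega$ we put
\[
\cZ(O):=\{(t,X_t(y));\ s_0<t<s_1,\ y\in O\}.
\]
If $\bw\in\cC_c^\infty(\cZ(O))$, then the flow of $\bv+\bw$ maps $O$ onto $X_t(O)$ and coincides with $X_t$ outside $O$.

\subsection{Fine shears}\label{ss21}

Let $\bxi,\bn$ be orthonormal and $\gamma,\eta>0$. Take a smooth periodic function $h$ such that $|h''|\le1$, with equality on all but a small part of the period. Take $\zeta\in\cC_c^\infty(O;[0,1])$ equal to one near a compact set that almost exhausts $O$. The field
\[
\vec W(y):=\lambda^{-2}(\bxi\,\partial_{\bn}-\bn\,\partial_{\bxi})\big(\zeta(y)h(\lambda\bn\cdot y)\big)
\]
is divergence-free, and $\nabla\vec W=\zeta h''(\lambda\bn\cdot y)\,\bxi\otimes\bn+O(\lambda^{-1})$. Near the compact set, $\vec W=\lambda^{-1}h'(\lambda\bn\cdot y)\bxi$, and the flow of this field preserves $\bn\cdot y$. So for suitable $h,\zeta$ and large $\lambda$ we have $\|\vec W\|_\infty\le\eta$ and $\|\nabla\vec W\|_\infty\le2$, and every $y\in O$ outside a set of measure $\eta$ satisfies
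\begin{equation}\label{good}
\nabla\vec W=\pm\bxi\otimes\bn\quad\text{along the $\vec W$-orbit of $y$ up to time $\gamma$},
\end{equation}
with a sign that depends only on $y$.

Let $I\subset(s_0,s_1)$ be an open interval, and let $\theta\in\cC_c^\infty(I)$ satisfy $0\le\theta\le2\gamma/|I|$ and $\int\theta=\gamma$. We call the field $\bw\in\cC_c^\infty(\cZ(O))$ given by
\begin{equation}\label{shear}
\bw(t,X_t(y)):=\theta(t)\nabla X_t(y)\vec W(y)
\end{equation}
a \emph{shear of type $(\bxi,\bn)$ and strain $\gamma$ on $I$}. It is divergence-free because $X_t$ preserves volume. As $\eta\to0$ with $\theta$ fixed,
\begin{equation}\label{shearest}
\|\bw\|_\infty+\|\partial_t\bw\|_Y+\big\|\nabla\bw\circ X_t-\theta\,\nabla X_t\nabla\vec W(\nabla X_t)^{-1}\big\|_\infty\to0
\end{equation}
uniformly in $t$. For the second term, write $\partial_t\bw=(\partial_t+\bv\cdot\nabla)\bw-\diver(\bw\otimes\bv)$ and observe that the material derivative of \eqref{shear} contains no derivative of $\vec W$.

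If $\bw$ is a finite sum of shears on disjoint intervals, the flow of $\bv+\bw$ is $X_t\circ\Psi_t$, where $\Psi_t$ is the flow of the sum of the fields $\theta\vec W$. We call a particle \emph{good} if it enters each shear at a point where \eqref{good} holds. All flows preserve measure, so the measure of the remaining particles of $O$ tends to zero with $\eta$. The same construction can be based on the flow of $\bv$ started at a later time $s_2$, and on open subsets of $X_{s_2}(O)$.

\subsection{Creating and removing a large stress}\label{ss22}

\begin{prop}\label{kin}
Let $|\be|=1$. There are arbitrarily large $N$ with the following property. For every open $O\subset\Omega$ and every $\eta>0$ there are a divergence-free $\bw\in\cC_c^\infty(\cZ(O))$ and a set $O'\subset O$ with $|O\setminus O'|\le\eta$ such that
\begin{equation}\label{kin1}
\sup_t\big(\|\bw\|_\infty+\|\partial_t\bw\|_Y\big)\le\eta,\qquad \sup_t\|\nabla\bw\|_\infty+\int_{s_0}^{s_1}\|\nabla\bw\|_\infty^2\le C_1N^{7/2},
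\end{equation}
and, for $y\in O'$ and $t\in[s_0,s_1]$, the propagator of $\bv+\bw$ satisfies
\begin{equation}\label{kin2}
|\bP(t,s_0)-N^2\bp\otimes\be|\le C_1N,\qquad \int_{s_0}^t|\bP(t,s)|^2\,ds\le C_1N^3 .
\end{equation}
Here $\bp=\bp(t,y)$ is a vector with $|\bp|\le C_0$, $\bp(s_1,y)=\vec0$ and
\begin{equation}\label{kin3}
|\bp\otimes\bp-\be\otimes\be|\le C_0\varkappa\qquad\text{for }t\in[s_0+N^{-1},s_1-N^{-1}].
\end{equation}
\end{prop}

\begin{proof}
Fix a unit vector $\be'\perp\be$. The parameter $\eta$ of the individual shears is chosen last. By \eqref{shearest} this gives the first bound in \eqref{kin1}, and $O'$ is the set of good particles.

\smallskip\noindent\emph{The case $|a|<1$.} Let $\bxi,\bn$ be orthonormal and let $\bQ$ be the orthogonal projection onto their span. The matrix $\bJ:=\cA(\bxi\otimes\bn)$ satisfies $\bJ^2=-\frac{1-a^2}4\bQ$. With
\[
\gamma:=\frac\pi{\sqrt{1-a^2}},\qquad \alpha:=\sqrt{\frac{1+a}{1-a}},\qquad \mu:=\frac{1+|a|}{1-|a|}>1,
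\]
we obtain
\begin{equation}\label{quarter}
e^{\pm\gamma\bJ}=\bI-\bQ\pm(\alpha\,\bxi\otimes\bn-\alpha^{-1}\bn\otimes\bxi).
\end{equation}
An \emph{$(\be,\be')$-cycle} consists of two consecutive shears of strain $\gamma$. Their types are $(\be',\be)$ and then $(\be,\be')$ if $a>0$, and the order is reversed if $a<0$. Whatever the two signs are, the product of the two matrices \eqref{quarter} has the form
\begin{equation}\label{cycle}
\bM=\bI-\bQ\pm(\mu\,\be\otimes\be+\mu^{-1}\be'\otimes\be').
\end{equation}
Thus a cycle stretches $\be$ and contracts $\be'$ for \emph{every} good particle.

Let $N:=\mu^r$ with a large integer $r$, and let $\delta:=N^{-3}$. On $(s_0,s_0+\delta)$ we perform $2r$ consecutive $(\be,\be')$-cycles, using intervals of equal length. On this interval $|\nabla X_t-\bI|\le C_1\delta$. By \eqref{shearest}, along a good trajectory $\nabla(\bv+\bw)$ differs from the ideal value $\pm\theta\,\bxi\otimes\bn$ by a term whose norm has integral at most $C_1\delta$ over each cycle. So the propagator over one cycle differs from \eqref{cycle} by at most $C_1\delta$, and the propagator over a part of a cycle is bounded by $C_0$. The operator norm of \eqref{cycle} is $\mu$. Hence the propagator over $j\le2r$ consecutive cycles differs from the product of the ideal matrices by at most
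\begin{equation}\label{proderr}
C_0\big((\mu+C_1\delta)^j-\mu^j\big)\le C_1r\delta\mu^j\le N^{-2}\mu^j .
\end{equation}
In particular it differs from $\pm\mu^j\be\otimes\be$ by at most $C_0$.

Between $s_0+\delta$ and $s_2:=s_1-\delta$ we put $\bw=\vec0$. It follows that
\begin{equation}\label{charged}
|\bP(t,s_0)-N^2\bp\otimes\be|\le C_0,\quad |\bp|\le C_0\qquad\text{for }t\in[s_0,s_2],
\end{equation}
where $\bp=\pm\bP(t,s_0+\delta)\be$ for $t\ge s_0+\delta$. The last propagator is that of $\bv$, which proves \eqref{kin3}.

Let $\bq$ be the unit vector in the direction of $\bP(s_2,s_0+\delta)\be$. It is a uniformly continuous function of the position of the particle at time $s_2$, because it is determined by the trajectory of $\bv$ through that position. We split $X_{s_2}(O)$, up to a null set, into finitely many open pieces such that on each of them $|\bq-\bq_0|\le N^{-2}$ for a constant unit vector $\bq_0$. In each piece we choose a unit vector $\bq_1\perp\bq_0$ and perform $r$ consecutive $(\bq_1,\bq_0)$-cycles on $(s_2,s_1)$, based on the flow started at $s_2$. If $j\le r$ of them have been completed at time $t$, then \eqref{cycle} and \eqref{proderr} give
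\[
|\bP(t,s_2)|\le C_0N,\qquad |\bP(t,s_2)\bq|\le C_0(\mu^{-j}+N^{-1}).
\]
Together with \eqref{charged}, this yields the first bound in \eqref{kin2} with $\bp(t):=\bP(t,s_2)\bp(s_2)$. At $t=s_1$ this vector has norm at most $C_0N^{-1}$ and may be replaced by zero.

By \eqref{proderr}, $|\bP(t,s)|\le C_0N^3$ for $s\le s_0+\delta$ and $|\bP(t,s)|\le C_0N$ for $s\ge s_0+\delta$. So the integral in \eqref{kin2} is at most $C_0(\delta N^6+N^2)$. Finally, $|\nabla\bw|\le C_0rN^3$, and $\bw$ vanishes outside two time intervals of length $\delta$. This gives \eqref{kin1}.

\smallskip\noindent\emph{The case $a=1$.} Let $N$ be large and $\delta:=N^{-1}$. On the two halves of $(s_0,s_0+\delta)$ we perform shears of strain $N$ and of types $(\be',\be)$ and $(\be,\be')$. On $(s_1-\delta,s_1)$ we undo the second one, that is, we use \eqref{shear} with the same strain and with $\vec W$ replaced by $-\vec W$. For a good particle,
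\begin{equation}\label{twoshears}
\nabla\Psi_t=(\bI+\gamma_2(t)\,\be\otimes\be')(\bI+\gamma_1(t)\,\be'\otimes\be).
\end{equation}
Here $|\gamma_1|$ grows from $0$ to $N$ during the first shear and then stays constant. The function $|\gamma_2|$ grows from $0$ to $N$ during the second shear and returns to $0$ during the third.

Since $\cA(\bL)=\bL$, we have $\bP(t,s)=\bG(t)\bG(s)^{-1}$ with $\bG(t):=\nabla X_t(\Psi_t)\nabla\Psi_t$. So the first bound in \eqref{kin2} and all the assertions on $\bp$ hold with $\bp:=N^{-2}\gamma_1\gamma_2\nabla X_t(\Psi_t)\be$. By \eqref{twoshears}, $|\bP(t,s)|\le C_0N^2$ for all $s\le t$, and $|\bP(t,s)|\le C_0N$ if $s\ge s_0+\delta$. This gives the second bound in \eqref{kin2}. The bound $|\nabla\bw|\le C_0N^2$ on two intervals of length $\delta$ gives \eqref{kin1}.

\smallskip\noindent\emph{The case $a=-1$.} Now $\bG$ is replaced by $\bG^{-T}$. We interchange the types of the two shears. Then $(\nabla\Psi_t)^{-T}$ has the form \eqref{twoshears}, and we conclude as before.
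\end{proof}

\subsection{One pulse of stress}\label{ss23}

We now apply Proposition~\ref{kin} to a union of thin layers parallel to $\be$.

\begin{prop}\label{pulse}
Let $U\subset\Omega$ be open, $|\be|=1$, $c\ge0$ and $\sigma>0$. Let $\bB_*\in L^1(\Omega)$ be positive definite a.e. There is a divergence-free $\bw\in\cC_c^\infty(\cZ(U))$ with $\|\bw\|_*\le\sigma$ such that $\bE:=\bB[\bv+\bw]-\bB[\bv]$, where both tensors start from $\bB_*$ at time $s_0$, satisfies
\begin{gather}
\|\bE(s_1)\|_1\le\sigma,\qquad \sup_t\|\bE(t)\|_1\le C_0c|U|+\sigma,\label{pulse1}\\
\big\|[\bE(t)-c\chi_{X_t(U)}\be\otimes\be]\big\|_Y\le C_0\varkappa c|U|+\sigma\quad\text{for }t\in[s_0+\sigma,s_1-\sigma].\label{pulse2}
\end{gather}
\end{prop}

\begin{proof}
If $c=0$ we take $\bw=\vec0$. Otherwise let $b:=\be\cdot\bB_*\be>0$. Approximating $c/b$ in $L^1(U,b\,dy)$, we find finitely many disjoint open cubes $Q\subset U$ and $\vartheta=\sum_Q\vartheta_Q\chi_Q$, $\vartheta_Q>0$, such that $\|\vartheta b-c\chi_U\|_1$ is small. Fix a unit vector $\bn\perp\be$ and put
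\[
O:=\bigcup_Q\big\{y\in Q;\ \lambda\bn\cdot y\in\mathbb Z+(0,\vartheta_QN^{-4})\big\}.
\]
Let $\bw$ be given by Proposition~\ref{kin}, and let $\tilde X_t$ be the flow of $\bv+\bw$. We write $o(1)$ for quantities that become arbitrarily small, uniformly in $t$, when we choose first $\vartheta$, then $N$ large, then $\lambda$ large and finally $\eta$ small.

As $\lambda\to\infty$, $N^4\chi_O\rightharpoonup^*\vartheta$ in $L^\infty(\Omega)$. Therefore
\begin{equation}\label{thin}
N^{7/2}\int_O(1+|\bB_*|)=o(1),\qquad N^4\int_Ob=c|U|+o(1).
\end{equation}
With \eqref{kin1} this gives $\|\bw\|_*=o(1)$.

The tensor $\bE(t)$ vanishes outside $X_t(O)$, and the integral of $|\bB[\bv](t)|$ over this set is $o(1)$. The particles of $O\setminus O'$ contribute $o(1)$ to $\bB[\bv+\bw]$, because by \eqref{kin1} the bound \eqref{Bbound} does not depend on $\eta$. For the particles of $O'$ we insert \eqref{kin2} into \eqref{Bv}. The error is at most $C_1N^3(1+|\bB_*|)$, and so
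\begin{equation}\label{Eform}
\bE(t)=e^{s_0-t}\big(N^4\chi_{O'}b\,\bp\otimes\bp\big)\circ\tilde X_t^{-1}+o(1)\qquad\text{in }L^1(\Omega).
\end{equation}
This proves \eqref{pulse1}.

Let $t$ be as in \eqref{pulse2} and put $\bz:=(\nabla X_t)\be$. By Gronwall's lemma, $|\tilde X_t^{-1}-X_t^{-1}|\le C_0\eta$. Both maps preserve measure, so
\[
(N^4\chi_Ob)\circ\tilde X_t^{-1}=(N^4\chi_Ob)\circ X_t^{-1}+o(1)\qquad\text{in }L^1(\Omega).
\]
By \eqref{kin3}, \eqref{Eform} and $|\bz-\be|\le C_0\varkappa$, the tensor in \eqref{pulse2} then differs from
\begin{equation}\label{osc}
\big((N^4\chi_O-\vartheta)\,b\,\bz\otimes\bz\big)\circ X_t^{-1}
\end{equation}
by at most $C_0\varkappa c|U|+o(1)$ in $L^1(\Omega)$.

It remains to show that \eqref{osc} tends to zero in $Y$ as $\lambda\to\infty$. On each cube, $N^4\chi_O-\vartheta=\phi'(\lambda\bn\cdot y)$, where $\phi$ is a periodic Lipschitz function independent of $\lambda$. By density we may replace $b\chi_Q$ with $\zeta\in\cC_c^\infty(Q)$. Let $\bphi\in\cV$ and $\hat\bphi:=\bphi\circ X_t$. Then $(\bz\otimes\bz):(\bD\bphi\circ X_t)=\bz\cdot\partial_{\be}\hat\bphi$. We integrate by parts, first in the direction $\be$ and then in the direction $\bn$:
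\[
\int_Q\phi'(\lambda\bn\cdot y)\,\zeta\bz\cdot\partial_{\be}\hat\bphi=\frac1\lambda\int_Q\phi(\lambda\bn\cdot y)\,\partial_{\bn}\big(\partial_{\be}(\zeta\bz)\cdot\hat\bphi\big).
\]
This functional is $O(\lambda^{-1})$ in $V^*$, and hence in $Y$, uniformly in $t$.
\end{proof}

\subsection{Iteration}

For $\ell\in Y$ define
\[
\cN(\ell):=\inf\Big\{\int_\Omega\tr\bS;\ \bS\in L^1(\Omega)\text{ positive semidefinite},\ \ell+a[\bS]=0\Big\}.
\]
The functional $\cN$ is subadditive. If $\ell=[\bT]$, we may take $\bS=(|\bT|\bI-\sgn(a)\bT)/|a|$. Hence $\|\ell\|_Y\le\cN(\ell)\le C_0\|\ell\|_Y$.

\begin{prop}\label{step}
Let $\bv$ be a subsolution with $m:=\sup_t\cN(\ell[\bv])>0$, and let $\sigma>0$. There is a divergence-free $\bw\in\cC_c^\infty((t_0,\infty)\times\Omega)$ with $\|\bw\|_*\le\sigma$ such that, on $[t_0,T]$,
\[
\|\bB[\bv+\bw]-\bB[\bv]\|_1\le C_0m,\qquad \cN(\ell[\bv+\bw])\le\Big(1-\frac1{2d}\Big)m .
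\]
\end{prop}

\begin{proof}
Now $o(1)$ denotes quantities that become arbitrarily small, uniformly on $[t_0,T]$, when we choose first the field $\bS$, then the cells and then the tolerance $\sigma'$ introduced below.

The residual is continuous and vanishes at $t_0$. At the nodes of a fine partition of $[t_0,T]$ we approximate almost optimal tensors in the definition of $\cN$ by continuous ones, and we interpolate affinely in time. We obtain a continuous positive semidefinite $\bS$, compactly supported in $(t_0,T]\times\Omega$, with
\[
\|\ell[\bv]+a[\bS]\|_Y=o(1),\qquad \int_\Omega\tr\bS\le m+o(1).
\]
Fix $t''>t'>t_0$ such that $\bS=\bO$ for $t\le t''$. Extend $\bv$ smoothly and $\bS$ continuously up to time $T+1$, keeping $\bv$ divergence-free and both fields compactly supported in $\Omega$. Let $X_t$ be the flow of $\bv$ started at $t'$.

We split $\Omega$, up to a null set, into finitely many small open sets $U_j$. The set of trajectories that start in $U_j$ is called a \emph{column}. For each $j$ we choose closely spaced times $t'=s^j_0<s^j_1<\cdots$, with $s^j_1<t''$ and with the last one in $(T,T+1)$. We require that \emph{all the times $s^j_i$ with $i\ge1$ be distinct}. The \emph{cells} are the sets
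\[
\{(t,X_t(y));\ s^j_i\le t<s^j_{i+1},\ y\in U_j\}.
\]
On each cell let $\bS^\sharp$ be the value of $\bS$ at one of its points. Let $c$ be the largest eigenvalue of $\bS^\sharp$, let $\be$ be a corresponding unit eigenvector, and put $\bS^\flat:=c\,\be\otimes\be$. For $t<t'$ put $\bS^\sharp=\bS^\flat=\bO$. Then $\|\bS-\bS^\sharp\|_1=o(1)$, the tensor $\bS^\sharp-\bS^\flat$ is positive semidefinite, and
\begin{equation}\label{gain}
\int_\Omega\tr(\bS^\sharp-\bS^\flat)\le\Big(1-\frac1d\Big)m+o(1).
\end{equation}

In each column we go through the cells in the order of time. In each cell we apply Proposition~\ref{pulse} with tolerance $\sigma'$, taking for $\bB_*$ the tensor produced by $\bv$ and the perturbations already chosen. Nothing is done in the first cell, where $c=0$. Different columns do not influence each other. Let $\bw$ be the sum of all the perturbations. Then $\|\bw\|_*=o(1)$.

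By the first bound in \eqref{pulse1} and Proposition~\ref{stress}(i), the pulses completed before time $t$ contribute $o(1)$ to $\bB[\bv+\bw](t)-\bB[\bv](t)$ in $L^1(\Omega)$. Summing the second bound in \eqref{pulse1} over the columns gives the first assertion.

If $\sigma'$ is small, each $t$ lies within distance $\sigma'$ of at most one of the times $s^j_i$, $i\ge1$. So \eqref{pulse2} applies in all columns but one, with $\varkappa=o(1)$. By \eqref{pulse1}, the remaining column contributes at most $C_0|U_j|\sup|\bS|+\sigma'=o(1)$. Hence
\[
\big\|\big[\bB[\bv+\bw]-\bB[\bv]-\bS^\flat\big]\big\|_Y=o(1).
\]
The other new terms of the residual are $\partial_t\bw+[\bD\bw-\bw\otimes\bv-\bv\otimes\bw-\bw\otimes\bw]$, and they are $o(1)$ in $Y$. Consequently $\ell[\bv+\bw]=-a[\bS^\sharp-\bS^\flat]+o(1)$, and \eqref{gain} completes the proof.
\end{proof}

The field $\bv+\bw$ is again a subsolution with the same initial value. We apply Proposition~\ref{step} repeatedly, with rapidly decreasing tolerances, and stop if the residual vanishes. The velocities converge uniformly and in $L^2(t_0,T;V)$ to a field $\tilde\bv$ that satisfies \eqref{real1}. The increments of the stress in $\cC([t_0,T];L^1(\Omega))$ sum to at most $2dC_0m$, and the limit of the stresses is $\bB[\tilde\bv]$ by Proposition~\ref{stress}(ii). This gives \eqref{real2}. The residuals tend to zero in $\cC([t_0,T];Y)$, so $\tilde\bv$ is a solution. \qed

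\section{Proof of Theorem~\ref{main}}\label{S3}

Subsection~\ref{ss31} reduces the theorem to a statement about the velocity. Subsection~\ref{ss32} constructs subsolutions whose residual dissipates energy. Their compactness under a bound on $\Theta$ is proved in Subsection~\ref{ss33}, and Subsection~\ref{ss34} combines it with Theorem~\ref{real}.

\subsection{The tensor \texorpdfstring{$\bF$}{F} and the energy}\label{ss31}

Let $\bv$ be a solution on $[0,T]$ with the data of Theorem~\ref{main}, and let $\bB:=\bB[\bv]$. Then \eqref{weakv} holds. By \eqref{Bode} and $\tr\cA(\bL)=0$,
\begin{equation}\label{logdet}
\ln\det\hat\bB(t)-\ln\det\bB_0=\int_0^t(\tr\hat\bB^{-1}-d).
\end{equation}
Since $\ln\det\hat\bB\le\tr\hat\bB$, we infer that $\tr\bB^{-1}\in L^1(Q_T)$, and then that $\ln\det\bB\in\cC([0,T];L^1(\Omega))$.

For a.a. $y$ let $\hat\bF$ solve the linear problem
\[
\partial_t\hat\bF=\cA(\bL)\hat\bF-\tfrac12(\bI-\hat\bB^{-1})\hat\bF,\qquad \hat\bF(0)=\bF_0 .
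\]
Then $\det\hat\bF>0$. The tensors $\hat\bF\hat\bF^T$ and $\hat\bB$ solve the same linear initial value problem, so they coincide and $\hat\bB^{-1}\hat\bF=\hat\bF^{-T}$. The function $\hat\bF$ is continuous in $t$ for a.a. $y$, and $\|\hat\bF(t)\|_2^2=\int_\Omega\tr\bB(t)$ is continuous. Hence $\hat\bF$ and $\bF:=\hat\bF\circ X_t^{-1}$ belong to $\cC([0,T];L^2(\Omega))$. Integrating $\partial_t(\hat\bF:\bA(X_t))$ over $(0,t)\times\Omega$ gives \eqref{weakF}.

By \eqref{logdet}, the quantity \eqref{excess} is the case $t_0=0$ of
\begin{equation}\label{excess2}
\begin{split}
\cE(t)={}&\frac12\Big(\|\bv\|_2^2+\int_\Omega\tr\bB[\bv]\Big)\Big|_{t_0}^t\\
&+\int_{t_0}^t\Big(\|\bD\bv\|_2^2+\frac12\int_\Omega\tr(\bB[\bv]-\bI)-\langle\vec f,\bv\rangle\Big).
\end{split}
\end{equation}
From now on we use \eqref{excess2} for solutions and subsolutions that start at any time $t_0$. Solutions on adjacent intervals can be concatenated, and $\cE$ is additive under this operation. For a subsolution, the trace of \eqref{Bode} gives
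\begin{equation}\label{work}
\cE(t)=\int_{t_0}^t\langle\ell[\bv],\bv\rangle .
\end{equation}

\subsection{Approximation and a~priori estimates}\label{ss32}

We begin with the Stokes operator $\cL\bz:=\partial_t\bz+[\bD\bz]$, to which we add a dissipation $\beta\|\bD\bz\|_\infty$.

\begin{prop}\label{stokes}
Let $\bz_0,\bu\in\cV$ and $\beta,\sigma>0$. There is a smooth curve $\bz$ in a finite-dimensional subspace of $\cV$ such that $\bz(0)=\bz_0$ and, for all $t\in[0,T]$,
\begin{gather}
\|\cL\bz(t)-\bu\|_Y\le2\beta,\label{st1}\\
\frac12\|\bz(t)\|_2^2+\int_0^t\big(\|\bD\bz\|_2^2+\beta\|\bD\bz\|_\infty-\langle\bu,\bz\rangle\big)\le\frac12\|\bz_0\|_2^2+\sigma .\label{st2}
\end{gather}
\end{prop}

\begin{proof}
Let $\Lambda:V\to[0,\infty]$ be the Minkowski functional of the closure in $V$ of $\{\bphi\in\cV;\ \|\bD\bphi\|_\infty\le1\}$. It is convex, lower semicontinuous and homogeneous, and $\Lambda(\bphi)=\|\bD\bphi\|_\infty$ on $\cV$. Put
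\[
J(\bz):=\tfrac12\|\bD\bz\|_2^2+\beta\Lambda(\bz)-\langle\bu,\bz\rangle .
\]
For $h>0$ let $\bz_{j+1}$ minimize $J(\bz)+\frac1{2h}\|\bz-\bz_j\|_2^2$ over $V$, and let $\bd_j:=\bz_{j+1}-\bz_j$. Then
\[
r_{j+1}:=\bu-h^{-1}\bd_j-[\bD\bz_{j+1}]\in\beta\,\partial\Lambda(\bz_{j+1}).
\]
By homogeneity, $\langle r_{j+1},\bz_{j+1}\rangle=\beta\Lambda(\bz_{j+1})$ and $r_{j+1}\le\beta\Lambda$ on $V$. Proposition~\ref{dual} gives $\|r_{j+1}\|_Y\le\beta$.

We claim that $\sup_j\|\bD\bd_j\|_2\to0$ as $h\to0$. Testing with $\bd_j$ gives
\begin{equation}\label{descent}
J(\bz_{j+1})+h^{-1}\|\bd_j\|_2^2+\tfrac12\|\bD\bd_j\|_2^2\le J(\bz_j).
\end{equation}
Thus $\bz_1\rightharpoonup\bz_0$ in $V$ as $h\to0$, and the lower semicontinuity of $J$ yields $h^{-1}\|\bd_0\|_2^2+\|\bD\bd_0\|_2^2\to0$. For $j\ge1$, the monotonicity $\langle r_{j+1}-r_j,\bd_j\rangle\ge0$ implies
\[
\|\bd_j\|_2^2+2h\|\bD\bd_j\|_2^2\le\|\bd_{j-1}\|_2^2\le\|\bd_0\|_2^2 ,
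\]
and the claim follows. So for small $h$ the piecewise affine curve with $\bz(jh)=\bz_j$ satisfies $\|\cL\bz-\bu\|_Y\le\frac32\beta$.

Put $K(\bz):=J(\bz)+\frac12\|\bD\bz\|_2^2$. Testing with $\bz_{j+1}$ gives
\[
\tfrac12\|\bz_{j+1}\|_2^2+hK(\bz_{j+1})\le\tfrac12\|\bz_j\|_2^2 .
\]
By \eqref{descent}, the numbers $K(\bz_j)$ are bounded independently of $j$ and $h$. We now fix a small $h$ and replace the finitely many nodes $\bz_j$, $1\le j\le T/h+1$, by elements $\bphi_j\in\cV$ with $\|\bD\bphi_j\|_\infty\le\Lambda(\bz_j)$. By the definition of $\Lambda$, they can be taken arbitrarily close to $\bz_j$ in $V$. Since $K$ is convex, the new piecewise affine curve satisfies \eqref{st2} with $O(h)$ in place of $\sigma$, and it satisfies \eqref{st1} with $\frac74\beta$. It remains to extend the curve affinely to $t<0$ and to mollify it in time with a narrow even kernel.
\end{proof}

\begin{prop}\label{sub}
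Let $t_0\in[0,T)$, $\bv_0\in H$, and let $\bB_0\in L^1(\Omega)$ be positive definite a.e. For every $\beta>0$ there is a subsolution $\bv$ on $[t_0,T]$ with $\bv(t_0)=\bv_0$ and
\begin{equation}\label{subest}
\|\ell[\bv](t)\|_Y\le25\beta,\qquad \cE(t)\le3\beta-\frac\beta2\Theta(t)\qquad\text{for all }t\in[t_0,T].
\end{equation}
\end{prop}

\begin{proof}
We may assume that $t_0=0$. Write $\ell[\bv]=\cL\bv-g$ with $g:=\vec f+[\bv\otimes\bv-a\bB[\bv]]$. The value $g(0)$ is determined by the data.

\smallskip\noindent\emph{The initial layer.} Write $\bv_0=\sum_{j\ge0}\bphi_j$ with $\bphi_j\in\cV$ and $\|\bphi_j\|_2\le C4^{-j}$. Let $\bz^j$ be given by Proposition~\ref{stokes} with the data $\bphi_j$, $\vec0$, $2^{-j}$, $16^{-j}$ in place of $\bz_0$, $\bu$, $\beta$, $\sigma$. Then
\[
\sup_t\|\bz^j\|_2+\|\bz^j\|_{L^2(0,T;V)}+\int_0^T\|\bD\bz^j\|_\infty\le C4^{-j}.
\]
Take $\zeta\in\cC_c^\infty(-1,1)$ with $\zeta(0)=1$ and put $\bz:=\sum_j\zeta(2^jt)\bz^j$. The image of the $j$-th term under $\cL$ has norm at most $C2^{-j}$ in $Y$, so $\cL\bz\in\cC([0,T];Y)$.

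Next write $g(0)-\cL\bz(0)=\sum_j\bu^j$ with $\bu^j\in\cV$ and $\sum_j\|\bu^j\|_Y<\infty$. Choose $h_j>0$ with $h_j(1+\|\nabla\bu^j\|_\infty)\le2^{-j}$, and set
\[
\bv:=\bz+\sum_jt\,\zeta(t/h_j)\,\bu^j .
\]
Both series are locally finite for $t>0$. Moreover $\bv\in\cC([0,T];H)\cap L^2(0,T;V)$, $\Theta(T)<\infty$, $\cL\bv$ is continuous in $Y$ and $\cL\bv(0)=g(0)$. By Proposition~\ref{stress}(i), $g$ is continuous as well. So $\bv$ is a subsolution. We keep it on an interval $[0,t_1]$, $t_1>0$, on which $\|\ell[\bv]\|_Y\le\beta$ and $\Theta\le1$. There \eqref{work} gives $\cE\le\beta\Theta\le\frac32\beta-\frac\beta2\Theta$.

\smallskip\noindent\emph{Continuation.} Suppose that $\bv$ is defined up to $t_i<T$, with $\bv(t_i)\in\cV$. Choose $\bu_i\in\cV$ with $\|\bu_i-g(t_i)\|_Y\le\beta/4$. Continue $\bv$ by Proposition~\ref{stokes} with the data $\bv(t_i)$, $\bu_i$, $\beta$, $2^{-i}\beta$. Stop at the first time $t_{i+1}$ at which $\|g(t_{i+1})-g(t_i)\|_Y=\beta/4$, or at $T$ if there is no such time. On $[t_i,t_{i+1}]$ we have $\|\bu_i-g\|_Y\le\beta/2$, and so $\|\ell[\bv]\|_Y\le3\beta$. By \eqref{work} and \eqref{st2},
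\[
\cE(t)-\cE(t_i)=\int_{t_i}^t\langle\cL\bv-\bu_i,\bv\rangle+\langle\bu_i-g,\bv\rangle\le2^{-i}\beta-\frac\beta2\int_{t_i}^t\|\bD\bv\|_\infty .
\]
Hence
\begin{equation}\label{apriori}
\cE(t)\le\frac52\beta-\frac\beta2\Theta(t)
\end{equation}
wherever $\bv$ has been defined.

\smallskip\noindent\emph{The time $T$ is reached in finitely many steps.} Otherwise $t_i\nearrow t_\infty\le T$. By \eqref{apriori} and the inequalities of Korn and Young, $\bv\in L^\infty(0,t_\infty;H)\cap L^2(0,t_\infty;V)$ and $\Theta(t_\infty)<\infty$. So $\bB[\bv](t)$ converges in $L^1(\Omega)$ as $t\to t_\infty$, and $\cL\bv=\ell[\bv]+g$ is bounded in $Y$. Let $t_1\le s<t<t_\infty$. The function $r\mapsto\|\bv(s+r)-\bv(t-r)\|_2^2$ vanishes at $r=(t-s)/2$. Integrating its derivative, we find
\[
\|\bv(t)-\bv(s)\|_2^2\le C\int_s^t\big(\|\bD\bv\|_2^2+\|\bD\bv\|_\infty\big).
\]
Thus $\bv(t)$ converges in $H$, and $g(t)$ converges in $Y$, as $t\to t_\infty$. This contradicts the choice of the times $t_i$.

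\smallskip\noindent\emph{Smoothing.} At each $t_i$ the jump of $\partial_t\bv$ equals that of $\ell[\bv]$, so its norm in $Y$ is at most $6\beta$. The left piece $\bv^-$ is defined and smooth also beyond $t_i$. On $[t_i,t_i+h]$ we replace $\bv$ by $\bv+\zeta_h(\bv^--\bv)$, where $\zeta_h$ decreases smoothly from $1$ to $0$, is constant near the endpoints and satisfies $|\zeta_h'|\le2/h$. This changes $\bv$ and $\nabla\bv$ uniformly by $O(h)$, and $\partial_t\bv$ by at most $18\beta+O(h)$ in $Y$. By Proposition~\ref{stress}(ii), \eqref{subest} holds for small $h$.
\end{proof}

\subsection{Compactness of \texorpdfstring{$\{\bB[\bv_k]\}$}{the stresses} under a bound on \texorpdfstring{$\Theta$}{Theta}}\label{ss33}

\begin{prop}\label{compact}
Let $\bv_k$ be subsolutions with the same data $\bv_0,\bB_0$ at time $t_0$, and let $t_1\in(t_0,T]$. Assume that $\sup_t\|\ell[\bv_k]\|_Y\to0$ and $\Theta_k(t_1)\le M$. Then a subsequence converges in $L^2(t_0,t_1;H)$ to a solution $\bv$ on $[t_0,t_1]$ with the same data. It satisfies $\Theta(t_1)\le M$ and $\cE\le0$ on $[t_0,t_1]$.
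\end{prop}

Put $Q:=(t_0,t_1)\times\Omega$ and $\bB_k:=\bB[\bv_k]$. By \eqref{work}, $\cE_k\to0$ uniformly on $[t_0,t_1]$. So $\bv_k$ is bounded in $L^\infty(t_0,t_1;H)\cap L^2(t_0,t_1;V)$, and $\partial_t\bv_k$ is bounded in $L^2(t_0,t_1;Y)$. We pass to subsequences without relabeling. The Aubin--Lions lemma gives a field $\bv\in\cC_{weak}([t_0,t_1];H)$ such that $\bu_k:=\bv_k-\bv$ tends to zero weakly in $L^2(t_0,t_1;V)$, strongly in $L^2(Q)$, and weakly in $H$ at every time. By lower semicontinuity, $\Theta(t_1)\le M$.

Korn's inequality in $L^q$, $q>2d$, and the compact embedding into $\cC^{0,1/2}$ give $\|\bu\|_{\cC^{0,1/2}}\le\sigma\|\bD\bu\|_\infty+C_\sigma\|\bu\|_2$ for $\bu\in V$ and every $\sigma>0$. Hence
\begin{equation}\label{holder}
\int_{t_0}^{t_1}\|\bD\bu_k\|_\infty\le2M,\qquad \int_{t_0}^{t_1}\|\bu_k\|_{\cC^{0,1/2}}\to0 .
\end{equation}
Let $\bB:=\bB[\bv]$, $b_0:=1+|\bB_0|$ and $b:=b_0\circ X_t^{-1}$. By \eqref{Bbound} and Proposition~\ref{flow}, $\bB_k\rightharpoonup\overline\bB$ in $L^1(Q)$, and $|\bB|+|\overline\bB|\le Cb$. Subtracting the limit equation, we obtain
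\begin{equation}\label{diffeq}
\partial_t\bu_k+\big[\bD\bu_k+a(\bB_k-\overline\bB)-\bv_k\otimes\bv_k+\bv\otimes\bv\big]=\ell[\bv_k].
\end{equation}
We shall also use that
\begin{equation}\label{tail}
\sup_k\int_{\{b>n\}}b\,|\bD\bu_k|\le2M\int_{\{b_0>n\}}b_0\to0\qquad\text{as }n\to\infty .
\end{equation}

The functions $\hat Z_k:=|\hat\bB_k-\hat\bB|/b_0$ and $Z_k:=\hat Z_k\circ(X^k_t)^{-1}$ are uniformly bounded. Let $z$ and $q$ be the weak limits in $L^2(Q)$ of $Z_k^2$ and $Z_k|\nabla\bu_k|$. The proof consists of three steps.

\medskip\noindent\textbf{Step 1:} For every $\phi\in\cC_c(Q)$,
\begin{equation}\label{local}
\int_Q\phi\big(|\nabla\bu_k|^2+2a(\bB_k-\bB):\bD\bu_k\big)\to0 .
\end{equation}

\noindent\textbf{Step 2:} $q\le2bz$ a.e. in $Q$.

\medskip\noindent\textbf{Step 3:} $\bB_k\to\bB$ in $\cC([t_0,t_1];L^1(\Omega))$, which implies the proposition.

\begin{proof}[\bf Ad Step 1]
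The integrand is bounded in $L^1(Q)$. By linearity and density it is enough to take $\phi=\theta(t)\zeta(x)^2$ with $\theta\in\cC_c^\infty(t_0,t_1)$ and $\zeta\in\cC_c^\infty(\Omega)$. With $\curl\bu:=\nabla\bu-(\nabla\bu)^T$, define on $\R^d$
\[
\mathcal T\bu:=-\diver\big(\zeta(1-\Delta)^{-1}(\zeta\curl\bu)\big).
\]
This operator is bounded and symmetric in $L^2$. Its values are divergence-free and supported in the support of $\zeta$. For divergence-free $\bu$ we have $\diver\curl\bu=\Delta\bu$. Hence $\mathcal T\bu=\zeta^2\bu+\mathcal K\bu$, where $\mathcal K$ is a pseudodifferential operator of order $-1$, and so
\begin{equation}\label{lower}
\|\bD\mathcal T\bu-\zeta^2\bD\bu\|_2\le C\|\bu\|_2,\qquad \|\bD\mathcal T\bu-\zeta^2\bD\bu\|_\infty\le C\|\bu\|_{\cC^{0,1/2}} .
\end{equation}

We test \eqref{diffeq} with $\theta\mathcal T\bu_k$. To justify this, one first uses $\theta\,\omega*\mathcal T(\omega*\bu_k)$, where $\omega$ is an even mollifier in space. This field takes values in $\cV$. Its symmetric gradient is bounded by $C\|\bD\bu_k(t)\|_\infty$ and converges in $L^2(\Omega)$, so the mollification can be removed by dominated convergence.

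The time derivative gives $-\frac12\int_Q\theta'\bu_k\cdot\mathcal T\bu_k$, which tends to zero. The right-hand side tends to zero by \eqref{holder}. In the other terms, \eqref{holder} and \eqref{lower} allow us to replace $\bD\mathcal T\bu_k$ with $\zeta^2\bD\bu_k$.

In the convective term we write $\bv_k\otimes\bv_k-\bv\otimes\bv=\bu_k\otimes\bv_k+\bv\otimes\bu_k$ and integrate by parts. Its integral over $\Omega$ becomes
\[
-\int_\Omega\Big(\tfrac12|\bu_k|^2\bv_k\cdot\nabla\zeta^2+(\bu_k\cdot\bv)\,\bu_k\cdot\nabla\zeta^2+\zeta^2(\bu_k\otimes\bu_k):\bD\bv\Big).
\]
This is bounded by $C\|\bu_k\|_\infty+C\|\bD\bv\|_\infty\|\bu_k\|_2^2$, which tends to zero in $L^1(t_0,t_1)$ by \eqref{holder} and dominated convergence. In the viscous term we use
\[
\int_\Omega\zeta^2\big(2|\bD\bu_k|^2-|\nabla\bu_k|^2\big)=\int_\Omega\nabla^2\zeta^2:(\bu_k\otimes\bu_k).
\]
We arrive at \eqref{local} with $\overline\bB$ in place of $\bB$. Finally, $\int_Q\phi(\overline\bB-\bB):\bD\bu_k\to0$, by weak convergence on $\{b\le n\}$ and by \eqref{tail} on $\{b>n\}$.
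\end{proof}

\begin{proof}[\bf Ad Step 2]
By Proposition~\ref{flow}, $|\bB_k-\bB|\le bZ_k+r_k$, where $r_k\to0$ in $L^\infty(t_0,t_1;L^1(\Omega))$. On $\{b\le n\}$ the sequence $bZ_k|\bD\bu_k|$ is bounded in $L^2$. Together with \eqref{holder} and \eqref{tail}, this shows that $-2a(\bB_k-\bB):\bD\bu_k$ is uniformly integrable and that its weak limit $h\in L^1(Q)$ satisfies $|h|\le2bq$. By \eqref{local} and the Cauchy--Schwarz inequality,
\[
\Big(\int_Q\phi q\Big)^2\le\int_Q\phi z\int_Q\phi h\qquad\text{for all non-negative }\phi\in\cC_c(Q).
\]
At Lebesgue points this gives $q^2\le zh\le2bzq$.
\end{proof}

\begin{proof}[\bf Ad Step 3]
We subtract the equations \eqref{Bode} for $\hat\bB_k$ and $\hat\bB$ and use $|\hat\bB|\le Cb_0$. This gives
\[
\partial_t\hat Z_k^2\le4\|\bD\bv_k\|_\infty\hat Z_k^2+C\hat Z_k|\bL_k-\bL| ,
\]
and therefore
\begin{equation}\label{gron}
\hat Z_k^2(t,y)\le C\int_{t_0}^t\hat Z_k|\bL_k-\bL|(s,y)\,ds .
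\end{equation}
By Proposition~\ref{flow}, $\bL_k-\bL-\nabla\bu_k\circ X^k_t\to0$ in $L^2(Q)$. For the same reason, $\hat Z_k^2$ and $\hat Z_k|\bL_k-\bL|$ converge weakly to $\hat z:=z\circ X_t$ and $q\circ X_t$. By Step~2,
\[
\hat z(t,y)\le Cb_0(y)\int_{t_0}^t\hat z(s,y)\,ds .
\]
Gronwall's lemma, applied for each fixed $y$, shows that $z=0$, and so $q=0$. Now \eqref{gron} gives $\sup_t\hat Z_k\to0$ in $L^2(\Omega)$. By dominated convergence and Proposition~\ref{flow}, $\bB_k\to\bB$ in $\cC([t_0,t_1];L^1(\Omega))$.

Thus $\overline\bB=\bB[\bv]$ and $\bv$ is a solution. Weak lower semicontinuity in \eqref{excess2} yields $\cE(t)\le\lim_k\cE_k(t)=0$ for every $t\in[t_0,t_1]$.
\end{proof}

\subsection{The energy inequality}\label{ss34}

Divide $[0,T]$ into finitely many intervals of length at most $\varepsilon$, and let $[t_0,t_1]$ be one of them. Suppose that we have a solution on $[0,t_0]$ with $\bD\bv\in L^1(0,t_0;L^\infty(\Omega))$ and $\cE\le0$. For $t_0=0$ nothing is required. Let $\bv_k$ be the subsolutions on $[t_0,T]$ given by Proposition~\ref{sub} with $\beta=1/k$ and with the data $\bv(t_0)$, $\bB[\bv](t_0)$. There are two possibilities.

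\smallskip
\emph{First, $\liminf_k\Theta_k(t_1)<\infty$.} Then Proposition~\ref{compact} extends the solution to $[0,t_1]$ with the same two properties, and we move to the next interval. If this happens on every interval, we put $t_*:=T$.

\smallskip
\emph{Second, $\Theta_k(t_1)\to\infty$.} We apply Theorem~\ref{real} to $\bv_k$ and obtain a solution $\tilde\bv_k$ on the whole of $[t_0,T]$. By \eqref{real2} and \eqref{subest}, the terms of \eqref{excess2} that contain the stress change by at most $\frac{25}2(1+T)C_*/k$. By \eqref{real1}, the other terms change by at most $1/k$ if $\sigma$ is small. So $\tilde\bv_k$ satisfies
\[
\tilde\cE_k(t)\le\frac1k\Big(C_2-\frac12\Theta_k(t)\Big)\quad\text{for all }t\in[t_0,T],\qquad C_2:=4+\frac{25}2(1+T)C_* .
\]
Choose $k$ such that $C_2/k\le\varepsilon$ and $\Theta_k(t_1)\ge2C_2$. Then $\tilde\cE_k\le\varepsilon$ on $[t_0,T]$. Since $\Theta_k$ is non-decreasing, $\tilde\cE_k\le0$ on $[t_1,T]$. We continue the solution by $\tilde\bv_k$ and put $t_*:=t_0$.

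\smallskip
In both cases we obtain a solution on $[0,T]$ that satisfies \eqref{enineq}. If $t_*=0$, then $\bv\in\cC([0,T];H)$. If $t_*>0$, the energy inequality and the continuity of $\bB$ give $\limsup_{t\to0+}\|\bv(t)\|_2\le\|\bv_0\|_2$. So $\bv_0$ is attained strongly. In view of Subsection~\ref{ss31}, Theorem~\ref{main} is proved. \qed

\section{Extensions}\label{S4}

Consider a fluid with $n$ relaxation mechanisms, with moduli $G_i>0$, relaxation times $\tau_i>0$ and a common slip parameter. Equations \eqref{eq2} and \eqref{eq3} are replaced by
\begin{align}
\rho\partial_t\bv+\rho\diver(\bv\otimes\bv)+\nabla p-\diver\Big(2\nu\bD+a\sum_{i=1}^nG_i\bB_i\Big)&=\rho\vec f,\label{multi1}\\
\partial_t\bB_i+\bv\cdot\nabla\bB_i-\cA(\nabla\bv)\bB_i-\bB_i\cA(\nabla\bv)^T+\frac1{\tau_i}(\bB_i-\bI)&=\bO .\label{multi2}
\end{align}
For $n=2$ and $a=1$ this is the classical Burgers model, see \cite{MRT} and \cite[Sect.~4]{BLM}. In \eqref{excess}, the terms that contain $\bB$ are now summed over $i$.

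\begin{thm}\label{multi}
Let the assumptions of Theorem~\ref{main} hold for $\vec f$, $\bv_0$ and each of the tensors $\bF_{1,0},\dots,\bF_{n,0}$. Then there are $\bv$, $\bF_i$ and $\bB_i=\bF_i\bF_i^T$ with all the properties stated in Theorem~\ref{main}, including \eqref{enineq}. Here $G\bB$ is replaced by $\sum_iG_i\bB_i$ in \eqref{weakv}, and \eqref{weakF} holds for each $\bF_i$ with $\tau=\tau_i$.
\end{thm}

\begin{proof}
All the tensors $\bB_i[\bv]$ are given by \eqref{Bv} with the same propagator, the two weights being $e^{(t_0-t)/\tau_i}$ and $\tau_i^{-1}e^{(s-t)/\tau_i}$. So Proposition~\ref{kin} needs no change.

In Proposition~\ref{pulse} we add $(s_1-s_0)\max_i\tau_i^{-1}$ to $\varkappa$, and we take $b:=\sum_iG_ib_i$ with $b_i:=\be\cdot\bB_{i,*}\be$. Formula \eqref{Eform} holds for each $\bE_i$, with $b_i$ in place of $b$ and with the factor $e^{(s_0-t)/\tau_i}$. Hence \eqref{pulse1} holds for each $G_i\bE_i$, and \eqref{pulse2} holds for $\sum_iG_i\bE_i$. The iteration then gives Theorem~\ref{real}, with \eqref{real2} for each $G_i\bB_i$.

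In Section~\ref{S3}, the argument of Subsection~\ref{ss31} applies to each $i$ separately, and \eqref{work} and Proposition~\ref{sub} are unchanged. In Subsection~\ref{ss33} we take $b_0:=1+\sum_i|\bB_{i,0}|$ and $\hat Z_k^2:=b_0^{-2}\sum_i|\hat\bB_{i,k}-\hat\bB_i|^2$. This only alters the constant in Step~2. In Subsection~\ref{ss34} only the value of $C_2$ changes.
\end{proof}

\end{document}
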